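# Kadison's problem for arbitrary subfactors: a criterion and a hyperfinite counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for a subfactor $N\subset M$ to contain a maximal abelian subalgebra of $M$, with no assumption on types or conditional expectations. It extends the positive solution of Kadison's problem beyond inclusions with expectation, and its proof uses no bicentralizer theory. We also construct irreducible hyperfinite subfactors, of type $\mathrm{II}_1$ and of every type $\mathrm{III}_\lambda$ with $0<\lambda\le1$, that contain no maximal abelian subalgebra of the ambient factor. This answers a question of Popa negatively and disproves a recently announced positive answer.

## 1. Introduction

All von Neumann algebras have separable predual, and inclusions are unital. "With expectation" means "the range of a faithful normal conditional expectation". We write $R$ for the hyperfinite $\mathrm{II}_1$ factor.

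An inclusion of factors $N\subset M$ has **Kadison's property** if $N$ contains a maximal abelian subalgebra (masa) of $M$. This forces irreducibility, $N'\cap M=\mathbb C$, and Kadison asked in 1967 whether the converse holds. An irreducible type I subfactor equals $M$, so that case is trivial.

Following [Po21], the inclusion is **$R$-ergodic** if $N$ contains a copy of $R$ that is irreducible in $M$. It is **MV-ergodic** if
$$\overline{\operatorname{conv}}^{\,w^*}\{uxu^*:u\in\mathcal U(N)\}\cap\mathbb C1\neq\emptyset\qquad\text{for all }x\in M.$$

### Previous results

For irreducible subfactors with expectation, Popa [Po81] proved Kadison's property when $N$ is of type II. Marrakchi [Ma25, Theorem A] proved it unless $N$ is of type $\mathrm{III}_1$ with nontrivial bicentralizer, and removed this exception in [Ma26]. Connes' bicentralizer conjecture has since been proved by Houdayer and Marrakchi [HM26], and its relative version in [OAI26] and [Zh26]. The case with expectation is therefore settled.

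Without an expectation, Ge and Popa [GP98] gave a counterexample in which $N$ is a free group factor. Popa [Po21] proved, for $N$ not of type I, that
$$\text{Kadison's property}\ \Rightarrow\ R\text{-ergodic}\ \Rightarrow\ \text{MV-ergodic}\ \Rightarrow\ \text{irreducible}.$$
He showed that the last two implications are strict and left the converse of the first open. That converse is asserted in [Ma26, Theorem A(1)], which we discuss below. Characterizing Kadison's property is stated as an open question in the introduction of [Ma26].

### New results

For $\xi\in M_*$ and $a,b\in M$, put $(a\xi b)(x)=\xi(bxa)$. We introduce the following *splitting property* of an inclusion $N\subset M$.

> **(S)** For every normal state $\theta$ on $M$ and every $\varepsilon>0$, there are $a,b\in N$ with
> $$\|a\theta a^*-b\theta b^*\|+\|a\theta b^*\|<\varepsilon\,\theta(a^*a).$$

**Theorem A.** *Let $N\subset M$ be any inclusion of factors, with $N$ not of type I. The following are equivalent.*

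1. *$N$ contains a masa of $M$.*
2. *The inclusion is MV-ergodic and satisfies (S).*
3. *For all normal states $\varphi,\psi$ on $M$ and all $\varepsilon>0$, there is $a\in N$ with $\|a(\varphi-\psi)a^*\|<\varepsilon\,\varphi(a^*a)$.*

The splitting can be supplied by a subalgebra of $N$, which need not be irreducible. This gives the following extension of the main theorem of [Ma25].

**Theorem B.** *Let $N\subset M$ be an irreducible inclusion of factors. Suppose that some von Neumann subalgebra $Q\subset N$ with no type I summand is with expectation in $M$. Then $N$ contains a masa of $M$ if and only if $N\subset M$ is MV-ergodic. In particular, $N$ contains a masa of $M$ if*

* *(a) $N$ is generated by $Q$ and a group of unitaries that normalizes $Q$ and is amenable as a discrete group, or*
* *(b) $N$ is hyperfinite.*

Taking $Q=N$ in (a) recovers the whole case with expectation.

For an example beyond that case, let a countably infinite amenable group $G$ act outerly on a $\mathrm{II}_1$ factor $Q$. Put $N=Q\rtimes G$ and $M=\langle N,e_Q\rangle$. This is an irreducible $\mathrm{II}_1\subset\mathrm{II}_\infty$ inclusion, so it has no expectation. However, the projections $p_g=u_ge_Qu_g^*\in Q'\cap M$ sum to $1$ and satisfy $p_gMp_g=Qp_g$. Thus $Q$ is with expectation in $M$, and (a) applies. For nonamenable $G$ the same inclusion is not MV-ergodic [Po21, Theorem 3.2], so MV-ergodicity is not automatic in Theorem B.

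MV-ergodicity turns out to be exactly the stable form of Kadison's property.

**Corollary C.** *Let $N\subset M$ be any inclusion of factors, and let $Q$ be any factor not of type I. Then $N\bar\otimes Q$ contains a masa of $M\bar\otimes Q$ if and only if $N\subset M$ is MV-ergodic.*

Finally, (S) can fail even when both factors are hyperfinite. Let $R_\lambda$ be the hyperfinite $\mathrm{III}_\lambda$ factor, for $0<\lambda\le1$.

**Theorem D.** *Let $N$ be $R$ or some $R_\lambda$, and let $M$ be $R\bar\otimes\mathbf B(\ell^2)$ or some $R_\mu$. There is an irreducible embedding $N\subset M$ such that $N$ contains no masa of $M$. In particular, $R$-ergodicity does not imply Kadison's property.*

Theorem D contradicts [Ma26, Theorem A(1)], which asserts Kadison's property for all irreducible hyperfinite subfactors. The proof of Lemma 1.1 in that preprint uses the identity
$$\|\xi\|=\|\xi-\xi\circ E\|+\|\xi\circ E\|,$$
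where $E$ is the expectation onto the relative commutant of a diagonal matrix algebra. This identity is false: for the vector state of $(1,1)/\sqrt2$ on $M_2(\mathbb C)$, the two sides are $1$ and $2$.

The result for irreducible subfactors with expectation is unaffected. It follows from [Ma25, Theorem A] together with either [Ma26, Theorem B] or [HM26], and Theorem B proves it again.

## 2. Tools

Apart from standard von Neumann algebra theory, we use two published results.

**(T1)** [Po21, Proposition 2.3 and Corollary 2.6; Ma25, Proposition 4.1]. Kadison's property implies MV-ergodicity. An inclusion of factors $N\subset M$ is MV-ergodic if and only if, for every $\xi\in M_*$ with $\xi(1)=0$ and every $\varepsilon>0$, there are $u_1,\dots,u_n\in\mathcal U(N)$ with $\|\frac1n\sum_iu_i\xi u_i^*\|<\varepsilon$.

**(T2)** [Ma19; Ma25, Theorem 4.2]. If $Q\subset M$ is with expectation and $x\in M$, then $\overline{\operatorname{conv}}^{\,w^*}\{uxu^*:u\in\mathcal U(Q)\}$ meets $Q'\cap M$.

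We identify $M_*$ with Haagerup's $L^1(M)$. We identify $M_k(M)_*$ with the $k\times k$ matrices over $M_*$, through the pairing $\sum_{s,t}\xi_{st}(x_{ts})$. The following facts apply to $M$ and to each $M_k(M)$.

If $a_i$ are possibly rectangular matrices over $M$ with $\sum_i a_i^*a_i\le1$, then
$$\sum_i\|a_i\xi a_i^*\|\le\|\xi\|.\tag{1}$$
Indeed, write $\xi=\zeta\eta^*$ with $\|\zeta\|_2\|\eta\|_2=\|\xi\|$ and apply Cauchy–Schwarz.

Let $\theta\in M_*^+$. If $-C\theta\le\xi\le C\theta$, then $\xi=\theta^{1/2}x\theta^{1/2}$ for some $x=x^*\in M$ with $\|x\|\le C$. If $\theta$ is faithful, such $\xi$ (with $C$ arbitrary) are dense in the self-adjoint part of $M_*$. Hölder's inequality gives
$$\|\theta^{1/2}x\theta^{1/2}\|\le\theta(1)^{1/2}\,\theta(x^*x)^{1/2}.\tag{2}$$
If $\theta'\in M_*^+$ and $\theta'(1)=\theta(1)$, the Powers–Størmer inequality gives
$$\|\theta^{1/2}x\theta^{1/2}-\theta'^{1/2}x\theta'^{1/2}\|\le2\|x\|\,\theta(1)^{1/2}\|\theta-\theta'\|^{1/2}.\tag{3}$$

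## 3. The splitting property

In this section $N$ and $M$ need not be factors.

**Lemma 1.** *If $N$ has no type I summand and contains a masa $A$ of $M$, then (S) holds.*

*Proof.* Let $(\pi,H,\zeta)$ be the GNS representation of $\theta|_N$. Since $\pi(N)$ is not of type I, its commutant is not abelian. So $\pi(N)'$ contains a nonzero partial isometry $f$ with $f^*f\perp ff^*$. Take a unit vector $\zeta_1\in f^*fH$ and put $\zeta_2=f\zeta_1$. For all $x\in N$,
$$\langle\pi(x)\zeta_1,\zeta_1\rangle=\langle\pi(x)\zeta_2,\zeta_2\rangle,\qquad\langle\pi(x)\zeta_1,\zeta_2\rangle=0.$$
Approximate $\zeta_1,\zeta_2$ by $\pi(a)\zeta,\pi(b)\zeta$ with $a,b\in N$. The functionals $\xi_1=a\theta a^*-b\theta b^*$ and $\xi_2=a\theta b^*$ then satisfy
$$\|\xi_1|_N\|+\|\xi_2|_N\|<\varepsilon\,\theta(a^*a).$$

Let $(A_n)$ be an increasing sequence of finite-dimensional subalgebras generating $A$. The algebras $A_n'\cap M$ decrease to $A$. By weak\* compactness of the unit ball, for every $\xi\in M_*$,
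$$\sum_{p\text{ minimal in }A_n}\|p\xi p\|=\|\xi|_{A_n'\cap M}\|\ \longrightarrow\ \|\xi|_A\|\le\|\xi|_N\|.$$
For large $n$ we thus have $\sum_p(\|p\xi_1p\|+\|p\xi_2p\|)<\varepsilon\sum_p\theta(a^*pa)$. Hence, for some $p$, the pair $pa,pb$ satisfies the inequality in (S). ∎

For $\theta\in M_*^+$ and a column $v=(v_s)\in N^k$, we have $v\theta v^*=[v_s\theta v_t^*]\in M_k(M)_*^+$. Put
$$\theta_v=\sum_sv_s\theta v_s^*,\qquad\delta(v,\theta)=\big\|v\theta v^*-\tfrac1k\,1_k\otimes\theta_v\big\|.$$
Note that $\theta_v(1)=\theta(v^*v)$. A **$k$-partition** is a countable family $V$ of columns in $N^k$ with $\sum_{v\in V}v^*v=1$. We say that $\theta$ **splits over $N$** if, for every power of two $k\geq 2$ and every $\varepsilon>0$, some $k$-partition $V$ satisfies
$$\sum_{v\in V}\delta(v,\theta)\le\varepsilon\,\theta(1).\tag{4}$$

**Lemma 2.** *If (S) holds, every $\theta\in M_*^+$ splits over $N$.*

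*Proof.* Let $(\mathrm S_k)$ be the following statement: for every nonzero $\theta\in M_*^+$ and $\varepsilon>0$, there is $v\in N^k$ with $\delta(v,\theta)<\varepsilon\theta(v^*v)$.

*Step 1: $(\mathrm S_k)$ gives (4) for this $k$ and every $\theta$.* Take a maximal set $V$ of columns such that $\sum_{v\in V}v^*v\le1$ and each $v$ satisfies $\delta(v,\theta)<\varepsilon\theta(v^*v)$. It is countable, since each $\theta(v^*v)$ is positive. Put $r=(1-\sum_Vv^*v)^{1/2}$.

If $r\theta r\ne0$, apply $(\mathrm S_k)$ to $r\theta r$ to get a column $w$. A small positive multiple of $wr$ could then be added to $V$, contradicting maximality. So $r\theta r=0$. Adding the column with entries $r,0,\dots,0$ gives a $k$-partition satisfying (4).

*Step 2: $(\mathrm S_2)$ holds.* For the column $v$ with entries $a,b$, we have $\delta(v,\theta)\le\|a\theta a^*-b\theta b^*\|+2\|a\theta b^*\|$. Now apply (S).

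*Step 3: $(\mathrm S_k)$ implies $(\mathrm S_{2k})$.* Choose $v\in N^k$ with $\delta(v,\theta)<\varepsilon m$, where $m=\theta(v^*v)$. By Steps 1 and 2, there is a $2$-partition $W$ with $\sum_{w\in W}\delta(w,\theta_v)\le\varepsilon m$. For $w\in W$, put $z_w=(1_k\otimes w)v\in N^{2k}$. Then $\theta_{z_w}=(\theta_v)_w$, and the triangle inequality gives
$$\delta(z_w,\theta)\le\big\|(1_k\otimes w)\big(v\theta v^*-\tfrac1k1_k\otimes\theta_v\big)(1_k\otimes w)^*\big\|+\delta(w,\theta_v).$$
By (1), $\sum_w\delta(z_w,\theta)<2\varepsilon m=2\varepsilon\sum_w\theta(z_w^*z_w)$. So some $z_w$ satisfies the inequality in $(\mathrm S_{2k})$ with $2\varepsilon$. ∎

## 4. Proof of Theorem A

MV-ergodicity makes $\varphi-\psi$ small by an average of conjugations. The main step is to replace this average by a single conjugation. We use random phases, a device going back to Haagerup [Ha85] and also used in [Ma25, §2]. Splitting makes the resulting cross terms small.

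**Proposition 3.** *Let $N\subset M$ be an MV-ergodic inclusion of factors. Suppose that some faithful normal state $\theta$ on $M$ splits over $N$. Then condition 3 of Theorem A holds.*

*Proof.* Put $\xi=\varphi-\psi$ and fix $\varepsilon>0$. Make the following choices, in order.

* By (T1), choose $u_1,\dots,u_n\in\mathcal U(N)$ such that $\bar\xi=\frac1n\sum_iu_i\xi u_i^*$ has norm less than $\varepsilon$. Let $u$ be the column $(n^{-1/2}u_i)_i$, so that $u^*u=1$.
* Choose $\Xi\in M_n(M)_*$ and $C>0$ with $\|u\xi u^*-\Xi\|<\varepsilon$ and $-C(1_n\otimes\theta)\le\Xi\le C(1_n\otimes\theta)$.
* Choose a power of two $k\geq 2$ with $C\sqrt{n/k}<\varepsilon$.
* Choose a $k$-partition $V$ with $4Cn\big(\sum_{v\in V}\delta(v,\theta)\big)^{1/2}<\varepsilon$.

For $v\in V$, put $m_v=\theta(v^*v)$ and let $\tilde v=1_n\otimes v$, an $nk\times n$ matrix. Thus $\sum_v m_v=1$ and $\sum_v\tilde v^*\tilde v=1_n$.

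Let $z=(z_1,\dots,z_{nk})$ be a row of independent random variables, each uniform on $\{\pm1,\pm i\}$. Define the random elements
$$a_v=z\,\tilde v\,u\in N.$$
Since $\mathbb E(z^*z)=1_{nk}$, we have
$$\sum_v\mathbb E\,\varphi(a_v^*a_v)=1.\tag{5}$$

For $Y\in M_{nk}(M)_*$, put
$$O(Y)=\sum_{r\ne s}z_r\bar z_sY_{rs}=zYz^*-\sum_rY_{rr}.$$
Applying (1) to each of the last two terms gives $\mathbb E\|O(Y)\|\le2\|Y\|$. The entries of $\tilde vu$ are $n^{-1/2}v_su_i$, so
$$a_v\xi a_v^*=\sum_{s=1}^kv_s\bar\xi v_s^*+O(\tilde v\,u\xi u^*\,\tilde v^*).$$
By (1) and the first two choices,
$$\sum_v\mathbb E\|a_v\xi a_v^*\|\le3\varepsilon+\sum_v\mathbb E\|O(\tilde v\Xi\tilde v^*)\|.\tag{6}$$

Fix $v$, and put
$$Y=\tilde v\Xi\tilde v^*,\qquad T=1_n\otimes v\theta v^*,\qquad T_0=\tfrac1k1_{nk}\otimes\theta_v.$$
Since $-CT\le Y\le CT$, we can write $Y=T^{1/2}xT^{1/2}$ with $x\in M_{nk}(M)$ and $\|x\|\le C$. Both $T$ and $T_0$ have norm $nm_v$, and $\|T-T_0\|=n\delta(v,\theta)$. By (3), the functional $Y_0=T_0^{1/2}xT_0^{1/2}$ satisfies
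$$\|Y-Y_0\|\le2Cn\sqrt{m_v\,\delta(v,\theta)}.$$

Moreover, $O(Y_0)=\frac1k\theta_v^{1/2}y\,\theta_v^{1/2}$, where $y=\sum_{r\ne s}z_r\bar z_sx_{rs}$. The random variables $z_r\bar z_s$, indexed by ordered pairs $r\neq s$, are orthonormal. Therefore
$$\mathbb E\,\theta_v(y^*y)=\sum_{r\ne s}\theta_v(x_{rs}^*x_{rs})\le\sum_s\theta_v\big((x^*x)_{ss}\big)\le nkC^2m_v.$$
By (2), $\mathbb E\|O(Y_0)\|\le Cm_v\sqrt{n/k}$. Hence
$$\mathbb E\|O(Y)\|\le Cm_v\sqrt{n/k}+4Cn\sqrt{m_v\,\delta(v,\theta)}.$$

By Cauchy–Schwarz and the last two choices, the sum of these bounds over $v$ is less than $2\varepsilon$. So the left side of (6) is less than $5\varepsilon$. Comparing with (5), we find $v$ and a value of $z$ with $\|a_v\xi a_v^*\|<5\varepsilon\,\varphi(a_v^*a_v)$. ∎

The next step is an inductive construction in the style of [Po81].

**Proposition 4.** *Condition 3 of Theorem A implies condition 1.*

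*Proof.* Fix a faithful normal state $\varphi$ on $M$. Let $\psi$ be another faithful normal state, let $q\in N$ be a nonzero projection, and let $\varepsilon>0$. We claim that there are a nonzero projection $p\le q$ in $N$ and a scalar $c$ with
$$\|p(\psi-c\varphi)p\|<\varepsilon\,\psi(p).\tag{7}$$

Put $c=\psi(q)/\varphi(q)$ and $\xi=\psi-c\varphi$. Apply condition 3 to the states $q\psi q/\psi(q)$ and $q\varphi q/\varphi(q)$, obtaining $a\in N$. By polar decomposition, $h=|aq|\in qNq$ satisfies $\|h\xi h\|<\varepsilon\psi(h^2)$. After a small norm perturbation, we may assume that $h=\sum_jt_jp_j$ is a finite sum, with $t_j>0$ and orthogonal projections $p_j\le q$ in $N$. By (1),
$$\sum_jt_j^2\|p_j\xi p_j\|\le\|h\xi h\|<\varepsilon\sum_jt_j^2\psi(p_j).$$
So some $p_j$ satisfies (7), which proves the claim. By maximality, $q$ is then a countable sum of projections satisfying (7), each with its own scalar.

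Let $(\psi_n)$ be a sequence of faithful normal states, every tail of which is dense in the normal states. Inductively, we obtain partitions of unity $\mathcal P_n\subset N$, each refining the previous one, and scalars $c_{n,p}$ with
$$\sum_{p\in\mathcal P_n}\|p(\psi_n-c_{n,p}\varphi)p\|\le2^{-n}.$$
Let $A\subset N$ be the abelian von Neumann algebra they generate.

Take $x\in A'\cap M$ with $0\le x\le1$. The functional $a\mapsto\varphi(ax)$ on $A$ lies between $0$ and $\varphi|_A$. So it equals $a\mapsto\varphi(aa_0)$ for some $a_0\in A$. The element $y=x-a_0$ commutes with $A$, and $\varphi(pyp)=0$ for every projection $p\in A$. Hence
$$|\psi_n(y)|=\Big|\sum_{p\in\mathcal P_n}(\psi_n-c_{n,p}\varphi)(pyp)\Big|\le2^{-n}\|y\|.$$
By density, $y=0$. Thus $A'\cap M=A$. ∎

*Proof of Theorem A.* The implication 1 ⇒ 2 follows from (T1) and Lemma 1. The implication 2 ⇒ 3 follows from Lemma 2 and Proposition 3. The implication 3 ⇒ 1 is Proposition 4. ∎

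## 5. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* MV-ergodicity is necessary by (T1).

For sufficiency, let $E:M\to Q$ be a faithful normal expectation and let $\theta_0$ be a faithful normal state on $Q$. Since $Q$ contains a masa of itself, Lemmas 1 and 2 apply to the inclusion $Q\subset Q$. Thus $\theta_0$ splits over $Q$.

Put $\theta=\theta_0\circ E$. For $a,b\in Q$ we have $a\theta b^*=(a\theta_0b^*)\circ E$. So $\delta(v,\theta)\le\delta(v,\theta_0)$ for every column $v$ over $Q$. Hence the faithful state $\theta$ splits over $N$, and Propositions 3 and 4 give the masa.

It remains to check MV-ergodicity in cases (a) and (b). Let $x\in M$, and let $\mathcal C$ be the weak\*-closed convex hull of its $\mathcal U(N)$-orbit.

In case (a), the compact convex set $\mathcal C\cap Q'\cap M$ is nonempty by (T2). It is invariant under the given amenable group, so it contains a fixed point. This point lies in $N'\cap M=\mathbb C$.

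In case (b), average $x$ over the unitary groups of an increasing sequence of finite-dimensional algebras generating $N$. Any weak\* cluster point lies in $\mathcal C\cap N'\cap M$. ∎

For Corollary C we need one more lemma. For properly infinite $N$ it also follows from [Zh26]. Our proof, which covers finite $N$ as well, uses an idea of Kümmerer and Maassen [KM87].

**Lemma 5.** *Let $N\subset M$ be factors. Suppose that for every $\xi\in M_*$ with $\xi(1)=0$ and every $\varepsilon>0$, there is a sequence $(a_j)$ in $N$ with $\sum a_j^*a_j=1$ and $\|\sum a_j\xi a_j^*\|<\varepsilon$. Then $N\subset M$ is MV-ergodic.*

*Proof.* Let $\xi(1)=0$ and $\|\xi\|=1$. Choose $(a_j)$ for $\varepsilon=\frac12$. We may assume the family is finite, by replacing a sufficiently distant tail with the single element $(\sum_{j>n}a_j^*a_j)^{1/2}$.

Put $c=\sum a_ja_j^*$. Given isometries $s_1,\dots,s_m\in N$, the family $(m^{-1/2}s_la_j)_{l,j}$ has the same two properties, with $c$ replaced by $\frac1m\sum_ls_lcs_l^*$. We can therefore arrange that $c\le2$. If $N$ is finite, this follows from $\tau(c)=1$ and Dixmier's averaging theorem. If $N$ is infinite, use isometries with orthogonal ranges.

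Let $(h_l)$ list the self-adjoint elements
$$\frac{a_j+a_j^*}{\sqrt6},\qquad\frac{a_j-a_j^*}{i\sqrt6},\qquad h_0=\Big(\frac{2-c}{3}\Big)^{1/2}.$$
Then $\sum h_l^2=1$, so $\Omega(\eta)=\sum_l h_l\eta h_l$ defines a contraction of $M_*$. We have
$$\Omega(\xi)=\tfrac13\sum_j a_j\xi a_j^*+\Big(\tfrac13\sum_j a_j^*\xi a_j+h_0\xi h_0\Big).$$
By (1), the bracket has norm at most $\frac23$. So $\|\Omega(\xi)\|\le\frac56$, and
$$\|e^{\Omega-\mathrm{id}}\xi\|\le e^{-1}+\tfrac56(1-e^{-1})<\tfrac9{10}.$$

Let $\Phi_t$ be the average, over all choices of signs, of conjugation by the unitary $\exp(it\sum_l\pm h_l)$. Expanding the exponential gives $\Phi_t=\mathrm{id}+t^2(\Omega-\mathrm{id})+O(t^3)$ in operator norm on $M_*$. Hence $(\Phi_{1/\sqrt n})^n\to e^{\Omega-\mathrm{id}}$. So some average of $\mathcal U(N)$-conjugates of $\xi$ has norm less than $\frac9{10}$. Iterate this and apply (T1). ∎

*Proof of Corollary C.* Suppose that $N\subset M$ is MV-ergodic. The subalgebra $1\otimes Q$ is with expectation in $M\bar\otimes Q$. By (T2), any element of $M\bar\otimes Q$ can be averaged into $M\otimes1$, and then by $\mathcal U(N)$ into the scalars. So the tensor product inclusion is MV-ergodic, and Theorem B applies.

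Conversely, suppose that $N\bar\otimes Q$ contains a masa of $M\bar\otimes Q$. Represent $Q$ on a Hilbert space with orthonormal basis $(f_j)_{j\ge0}$, and let $\omega$ be the vector state of $f_0$. If $\xi\in M_*$ and $\xi(1)=0$, then (T1) gives arbitrarily small averages of functionals $u(\xi\otimes\omega)u^*$ with $u\in\mathcal U(N\bar\otimes Q)$.

The restriction of such a functional to $M\otimes1$ is $\sum_ju_{j0}\xi u_{j0}^*$. Here the matrix entries $u_{j0}\in N$ satisfy $\sum_ju_{j0}^*u_{j0}=1$. So Lemma 5 applies. ∎

## 6. Hyperfinite counterexamples

A density matrix on a finite-dimensional space $H_A\otimes H_B$ is called **PPT** if its partial transpose on $H_B$ is positive. This property is preserved by tensor products, by partial traces on either side, and by conjugation by unitaries $U_A\otimes U_B$.

In finite dimensions, a pure PPT state is a product state. We show that this fails for UHF algebras, and that the failure obstructs Kadison's property.

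Let $\mathfrak A$ and $\mathfrak B$ be two copies of the UHF algebra $\bigotimes_{\mathbb N}(M_2\otimes M_3)$. Let $\mathfrak A_n$ and $\mathfrak B_n$ be the algebras of the first $n$ sites. Fix faithful states $\chi,\chi'$ on $M_3$, and put
$$\alpha=\bigotimes_{\mathbb N}(\mathrm{tr}\otimes\chi),\qquad\beta=\bigotimes_{\mathbb N}(\mathrm{tr}\otimes\chi').$$

Let $K$ be the set of states on $\mathfrak A\otimes\mathfrak B$ that have marginals $\alpha,\beta$ and whose density on every $\mathfrak A_n\otimes\mathfrak B_n$ is PPT. It is weak\* compact and contains $\alpha\otimes\beta$.

### 6.1 A finite-dimensional ingredient

The next lemma says that "private states" can be approximated by PPT states. This was discovered by Horodecki, Horodecki, Horodecki and Oppenheim [HHHO05]. We include a known explicit construction; see [BH+14].

**Lemma 6.** *Let $L=2^m$ with $m\geq1$, and let $\varepsilon>0$. There are a power of two $d$ and density matrices $\gamma,\tilde\gamma$ on $(\mathbb C^L\otimes\mathbb C^d)_A\otimes(\mathbb C^L\otimes\mathbb C^d)_B$ such that:*

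* *$\tilde\gamma$ is PPT, and both of its marginals are tracial;*
* *$\|\gamma-\tilde\gamma\|_1<\varepsilon$;*
* *$\gamma^{1/2}\Pi_{ij}\gamma^{1/2}=\delta_{ij}\,\gamma/L$, where $\Pi_{ij}=(e_{ii}\otimes1)\otimes(e_{jj}\otimes1)$.*

*Proof.* By taking $m$-th tensor powers, it suffices to treat $L=2$. Let $(h_{ab})$ be the $d\times d$ tensor power of $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$, and write ${}^\Gamma$ for the partial transpose. On $\mathbb C^d_A\otimes\mathbb C^d_B$, put
$$U=\sum_{a,b}h_{ab}\,e_{ab}\otimes e_{ba},\qquad P=\sum_ae_{aa}\otimes e_{aa}.$$
Then $U$ is a self-adjoint unitary. The matrix $U^\Gamma=\sum h_{ab}\,e_{ab}\otimes e_{ab}$ is self-adjoint, and $(U^\Gamma)^2=dP$.

Writing the two copies of $\mathbb C^2$ first, define the density matrices
$$\gamma=\frac1{2d^2}\Big[(e_{11}\otimes e_{11}+e_{22}\otimes e_{22})\otimes1+(e_{12}\otimes e_{12}+e_{21}\otimes e_{21})\otimes U\Big],$$
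$$\nu=\frac1{2d}(e_{11}\otimes e_{22}+e_{22}\otimes e_{11})\otimes P,\qquad\tilde\gamma=\frac{\gamma+d^{-1/2}\nu}{1+d^{-1/2}}.$$

The marginals of $\gamma$ and $\nu$ are tracial, and $\|\gamma-\tilde\gamma\|_1\le2d^{-1/2}$. The matrix $p=d^2\gamma$ is a projection with $p\Pi_{ij}p=\delta_{ij}p/2$, which gives the third assertion.

Finally, $2d^2(\gamma+d^{-1/2}\nu)^\Gamma$ is the direct sum of an identity matrix and
$$\begin{pmatrix}\sqrt d\,P&U^\Gamma\\U^\Gamma&\sqrt d\,P\end{pmatrix}.$$
This block is positive because $|U^\Gamma|=\sqrt d\,P$. Take $d$ large. ∎

### 6.2 Pure PPT states

**Proposition 7.** *The set $K$ contains a pure state of $\mathfrak A\otimes\mathfrak B$.*

*Proof.* Let $x$ be a self-adjoint contraction in $\bigcup_n\mathfrak A_n\otimes\mathfrak B_n$, and let $\kappa>0$. Define $F(x,\kappa)$ to be the set of $\omega\in K$ that can be written as
$$\omega=\tfrac12(\omega_1+\omega_2)\quad\text{with}\quad|\omega_1(x)-\omega_2(x)|\ge\kappa,$$
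where $\omega_1,\omega_2$ are *arbitrary* states of $\mathfrak A\otimes\mathfrak B$.

This set is closed, by compactness of the state space. Countably many such sets cover all the non-pure states in $K$. By Baire's theorem, it suffices to show that $F(x,\kappa)$ has empty interior in $K$.

Fix $\omega\in K$ and any $n$ with $x\in\mathfrak A_n\otimes\mathfrak B_n$. Take $L=2^m$ and an arbitrarily small $\varepsilon>0$ such that
$$4(L^{-1/2}+4\sqrt\varepsilon)<\kappa.$$
We construct $\omega'\in K\setminus F(x,\kappa)$ with $\|(\omega'-\omega)|_{\mathfrak A_n\otimes\mathfrak B_n}\|\le\varepsilon$. We use $\tilde\gamma$ to select one of $L$ independent copies of $\omega|_{\mathfrak A_n\otimes\mathfrak B_n}$. A similar selection appears in the convex-split lemma of [ADJ17].

*Construction.* Let $\rho$ be the density of $\omega$ on $\mathfrak A_n\otimes\mathfrak B_n$, and put $\varrho=\rho^{\otimes L}$. Take $d,\gamma,\tilde\gamma$ from Lemma 6. Put
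$$\mathcal A=M_L\otimes M_d\otimes\mathfrak A_n^{\otimes L},\qquad W_A=\sum_{i=1}^Le_{ii}\otimes1\otimes S_i\in\mathcal U(\mathcal A),$$
where $S_i$ exchanges the first and the $i$-th copy of $\mathfrak A_n$. Define $\mathcal B$ and $W_B$ in the same way, and put $W=W_A\otimes W_B$. Consider the following densities in $\mathcal A\otimes\mathcal B$:
$$\sigma=W(\gamma\otimes\varrho)W^*,\qquad\tilde\sigma=W(\tilde\gamma\otimes\varrho)W^*.$$

Then $\tilde\sigma$ is PPT and $\|\sigma-\tilde\sigma\|_1<\varepsilon$. The marginal of $\tilde\sigma$ on $\mathcal A$ is $\mathrm{tr}\otimes\mathrm{tr}\otimes(\alpha|_{\mathfrak A_n})^{\otimes L}$, because this state is invariant under $W_A$. The same holds on $\mathcal B$ with $\beta$.

Embed $\mathcal A$ in $\mathfrak A$ by placing the $L$ copies of $\mathfrak A_n$, in order, on the first $nL$ sites, and placing $M_L\otimes M_d$ on the $M_2$-components of finitely many further sites. Embed $\mathcal B$ in $\mathfrak B$ likewise. Let $\omega'$ be the product of $\tilde\sigma$ with the restrictions of $\alpha$ and $\beta$ to all remaining tensor factors. Then $\omega'\in K$.

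*Closeness to $\omega$.* Let $y\in\mathfrak A_n\otimes\mathfrak B_n$. Write $y^{(i,j)}$ for $y$ placed on the $i$-th copy of $\mathfrak A_n$ and the $j$-th copy of $\mathfrak B_n$. Under our embeddings $y=y^{(1,1)}$, and $W^*yW=\sum_{i,j}\Pi_{ij}\otimes y^{(i,j)}$. By Lemma 6,
$$\sigma^{1/2}y\,\sigma^{1/2}=W\big(\gamma\otimes\varrho^{1/2}\,\bar y\,\varrho^{1/2}\big)W^*,\qquad\bar y=\frac1L\sum_{i=1}^Ly^{(i,i)}.\tag{8}$$
Taking traces gives $\operatorname{Tr}(\sigma y)=\omega(y)$. Hence $|\omega'(y)-\omega(y)|\le\varepsilon\|y\|$.

*The state $\omega'$ is not in $F(x,\kappa)$.* Take $y=x-\omega(x)1$, so that $\|y\|\le2$. With respect to $\varrho$, the $y^{(i,i)}$ are independent and centred, with variance at most $1$. By (8) and (2),
$$\|\sigma^{1/2}y\,\sigma^{1/2}\|_1\le\operatorname{Tr}(\varrho\,\bar y^2)^{1/2}\le L^{-1/2}.$$
By (3),
$$\|\tilde\sigma^{1/2}y\,\tilde\sigma^{1/2}\|_1\le L^{-1/2}+4\sqrt\varepsilon<\kappa/4.$$

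Suppose that $\omega'=\frac12(\omega_1+\omega_2)$ for states $\omega_1,\omega_2$. Since $\omega_j\le2\omega'$, the density of $\omega_j$ on $\mathcal A\otimes\mathcal B$ is $\tilde\sigma^{1/2}c_j\tilde\sigma^{1/2}$ for some $c_j$ with $\|c_j\|\le2$. So $|\omega_j(y)|<\kappa/2$ for $j=1,2$. Therefore $|\omega_1(x)-\omega_2(x)|<\kappa$. ∎

### 6.3 Proof of Theorem D

Let $\omega\in K$ be pure, with GNS triple $(\pi,H,\eta)$. Put
$$N=\pi(\mathfrak A\otimes1)'',\qquad B=\pi(1\otimes\mathfrak B)'',\qquad M=B'.$$
The algebras $N$ and $B$ commute and, by purity, generate $\mathbf B(H)$. So they are factors, $N\subset M$, and $N'\cap M=\mathbb C$.

Let $q\in N'$ be the projection onto $\overline{N\eta}$. The factor $N$ is isomorphic to $Nq$, which is the GNS factor of $\alpha$. This factor is:

* $R$, if $\chi$ is the trace;
* $R_\lambda$ with $0<\lambda<1$, if $\chi$ has density proportional to $\operatorname{diag}(1,1,\lambda)$;
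* $R_1$, if $\chi$ has density proportional to $\operatorname{diag}(1,2,3)$.

In the same way, the choice of $\chi'$ makes $B$ any of these factors.

*An inequality from the PPT condition.* Let $t$ denote transposition. Take $a,a'\in\mathfrak A_n$ and $b\in\mathfrak B_n$. The functional $\omega\circ(\mathrm{id}\otimes t)$ is a state on $\mathfrak A_n\otimes\mathfrak B_n$. Its Cauchy–Schwarz inequality, applied to $a\otimes t(b)$ and $a'\otimes1$, reads
$$|\omega(a'^*a\otimes b)|^2\le\omega(a^*a\otimes bb^*)\,\omega(a'^*a'\otimes1).$$
Take the supremum over $a'$ with $\omega(a'^*a'\otimes1)\le1$, letting $n$ grow. By density, we obtain
$$\|q\,y\,\zeta\|\le\|y^*\zeta\|\qquad\text{for all }\zeta\in qH,\tag{9}$$
for every $y$ in $B_0=\bigcup_n\pi(1\otimes\mathfrak B_n)$.

*The inequality extends over abelian subalgebras of $N$.* Let $A\subset N$ be an abelian von Neumann subalgebra. Consider $y=\sum_jp_jy_j$, where $(p_j)$ is a finite partition of unity by projections in $A$ and $y_j\in B_0$. Each $p_j$ commutes with $q$ and with $B_0$. So, for $\zeta\in qH$,
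$$\|qy\zeta\|^2=\sum_j\|qy_jp_j\zeta\|^2\le\sum_j\|y_j^*p_j\zeta\|^2=\|y^*\zeta\|^2.$$
These $y$ form a weakly dense $*$-subalgebra of $A\vee B$. By Kaplansky's density theorem for the strong\* topology, (9) holds for every $y\in A\vee B$.

*No masa of $M$ lies in $N$.* Suppose that $A\subset N$ is a masa of $M$. Then $(A\vee B)'=A'\cap M=A$, so
$$A\vee B=A'\supset N'.$$
Thus (9) gives $y^*y\le yy^*$ for every $y\in qN'q$. Applying this also to $y^*$ shows that every element of $qN'q$ is normal. So $qN'q$ is abelian. But $qN'q$ is the commutant of $Nq$ on $qH$, and hence $N\cong Nq$ is of type I. This is a contradiction.

*Identification of $M$.* If $B\cong R_\mu$, then $B$ acts standardly on the separable space $H$. So $M\cong B^{\mathrm{op}}\cong R_\mu$.

If $B\cong R$, then $M=B'$ is isomorphic to $R$ or to $R\bar\otimes\mathbf B(\ell^2)$. It cannot be finite, since then $N\subset M$ would be with expectation and Theorem B would give a masa. So $M\cong R\bar\otimes\mathbf B(\ell^2)$. ∎

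These inclusions are MV-ergodic, because $N$ is hyperfinite and irreducible. By Theorem A they fail (S). By Corollary C they acquire Kadison's property after tensoring with $R$.
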